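\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conv}[theo]{Convention}
\newtheorem{setup}[theo]{Setup}

\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\g}{\widehat{\mathfrak{g}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Bun}{\mathrm{Bun}}
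\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\iEnd}{\underline{\mathrm{End}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}

\title{Sheaves on $\Bun_G$ at an arbitrary $L$-parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an Atiyah class for the spectral action of Fargues--Scholze. Let $G$ be a quasisplit group whose Fargues--Scholze correspondence has finite fibres. We show that, at every semisimple parameter, twisted coherent sheaves on a finite \'etale cover of the stack of $L$-parameters form a direct factor of the category of sheaves on $\Bun_G$. This gives a formula for the cohomology of moduli spaces of local shtukas with no genericity assumption.
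\end{abstract}

\maketitle

\section{Introduction}

Our aim is to describe the sheaves on $\Bun_G$ with a given $L$-parameter, and through them the cohomology of moduli spaces of local shtukas, when the parameter may be arbitrarily degenerate. Let $E$ be a nonarchimedean local field of any characteristic, with residue characteristic $p$ and Weil group $W$. Let $G/E$ be a quasisplit connected reductive group, and put $k=\ol{\mathbb Q}_\ell$ with $\ell\neq p$. Write $\X$ for the stack of $L$-parameters over $k$ and $X$ for its coarse moduli space. Fargues--Scholze \cite{FS} construct an action $(F,A)\mapsto F*A$ of $\Perf(\X)$ on $\D(\Bun_G)=\D_{\mathrm{lis}}(\Bun_G,k)$, extending the Hecke operators $T_V$. For a representation $\pi$ of $G_b(E)$, the $\pi$-part of the compactly supported intersection cohomology of a tower of local shtuka spaces is, up to a twist and a shift, a complex
\[
i_1^*T_Vi_{b!}\pi .
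\]

Fix a semisimple parameter $\varphi$, with centralizer $S_\varphi$. Let $\D_\varphi$ be the category of sheaves with finitely many nonzero stalks, whose total cohomology has finite length and has only constituents of parameter $\varphi$. Let $\wh\X$ be the base change of $\X$ to the complete local ring of $X$ at $\varphi$. A subscript $\varphi$ on a category of coherent complexes means that they are supported over the closed point. The categorical local Langlands conjecture \cite[Conj.~X.1.4]{FS} predicts the following.

\begin{conj}\label{conj}
There is a $\Perf(\X)$-linear equivalence $\D_\varphi\cong\Coh(\wh\X)_\varphi$.
\end{conj}

Hansen--Johansson \cite{HJ} analyse the spectral action at generous parameters, where the fibre of $\X\to X$ is $[*/S_\varphi]$, and deduce a formula of Kottwitz type. In general this fibre contains parameters with monodromy, $\X$ is singular along it, and the strata of $\Bun_G$ are glued together nontrivially. We treat the general case under the following hypothesis.

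\begin{itemize}
\item[(Fin)] For each $b\in B(G)$, only finitely many irreducible representations of $G_b(E)$ have parameter $\varphi$.
\end{itemize}

By Cotner--Feng \cite{CF}, (Fin) holds for every $\varphi$ when $G$ is tamely ramified and $p$ does not divide the order of its Weyl group.

Let $\CC_\varphi\subseteq\D_\varphi$ be the thick subcategory generated by the geometric Eisenstein series of sheaves with elliptic parameter, on all Levi subgroups including $G$. It is expected to be all of $\D_\varphi$. Let $M$ be a Levi subgroup for which $\varphi$ is elliptic. The Hecke eigensheaves on $\Bun_M$ with eigenvalue $\varphi$ form a semisimple category, and we let $n(\varphi)$ be the number of its simple objects up to shift. Our main result is as follows.

\begin{theo}\label{main}
Assume \textup{(Fin)}. There is a bundle of algebras $\A$ on $\wh\X$ and a $\Perf(\X)$-linear decomposition
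\[
\D_\varphi\cong\Coh(\wh\X,\A)_\varphi\times\D'_\varphi .
\]
The first factor is the category of coherent $\A$-modules, and it contains $\CC_\varphi$. On the natural $\pi_0(S_\varphi)$-cover of $\wh\X$, the algebra $\A$ is a product of $n(\varphi)$ endomorphism algebras of nonzero vector bundles.
\end{theo}

After a finite \'etale cover, the first factor is thus a product of $n(\varphi)$ copies of the predicted category, including all of its non-perfect objects. We use no classical local Langlands correspondence, no Whittaker model and no multiplicity one theorem.

The theorem falls short of Conjecture \ref{conj} in two respects. First, we do not show that $\A$ is Morita trivial. We do have $n(\varphi)=1$ when $M$ is a torus or a product of general linear groups. Secondly, we do not show that $\D'_\varphi=0$. This follows from a conjecture of Takaya on sheaves with no constant terms (Corollary \ref{complement}). Neither point is needed for the following application, in which $c$ denotes the projection to the first factor.

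\begin{theo}\label{shtukas}
Assume \textup{(Fin)}. For each compact open subgroup $K\subseteq G(E)$ there is an object $\mathfrak A_K\in\Coh(\wh\X,\A)$ with the following property. Let $\pi$ be an irreducible representation of $G_b(E)$ of parameter $\varphi$ whose supercuspidal support has elliptic parameter, for example a constituent of a representation induced from a Borel subgroup. Then for all $V\in\Rep({}^LG^I)$,
\[
(i_1^*T_Vi_{b!}\pi)^K\cong\RHom_{\A}\bigl(\mathfrak A_K,\,V\otimes c(i_{b!}\pi)\bigr),
\]
compatibly with the actions of $W^I$ and of the Hecke algebra of $K$.
\end{theo}

The main tool is constructed in \S\ref{sec:at}, after the preliminaries of \S\ref{sec:action}. It is an Atiyah class for objects of $\D(\Bun_G)$, and it comes from the failure of a derived Hecke operator to commute with ordinary Hecke operators when their legs collide. It turns the morphism spaces in the fibre of $\D(\Bun_G)$ at $\varphi$ into Harish-Chandra bimodules for $\Lie S_\varphi$. In \S\ref{sec:fibre} we compare their central characters with Harder--Narasimhan points, and use translation functors to show that the fibre is semisimple when $\X$ is smooth at $\varphi$. In \S\ref{sec:coh} we lift the simple objects to sheaves that play the role of the structure sheaf, and prove Theorem \ref{main}. Section \ref{sec:cons} contains the applications and a comparison with earlier work.

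\section{Spectral action near a parameter}\label{sec:action}

We first fix notation. Choose an isomorphism $k\cong\mathbb C$, and an ${}^LG$-invariant form $(\,,)$ on $\g=\Lie\wh G$ which is rational and positive definite on cocharacters. It identifies the rational characters and cocharacters of any torus in $\wh G$. Write $\mu^+$ for the $\wh G$-dominant conjugate of a cocharacter $\mu$. We view the Harder--Narasimhan point $\nu_b$ as a dominant cocharacter of $\wh G$. Its sign is chosen so that, for a torus, the Hecke operator of a character $\lambda$ adds $\lambda$. Specialization increases $\nu_b$ in the dominance order, so it increases $|\nu_b|$. The left adjoint of $i_b^*$ is denoted $i_{b\sharp}$. The cone of $i_{b\sharp}\to i_{b!}$ is supported on the proper generizations of $b$.

\begin{conv}\label{conv}
When $!$-pushforward and excision are needed, we use the six functor formalism obtained from Berkovich motives by base change along the $\ell$-adic realization. On $\Bun_G$ it gives $\D(\Bun_G)$ with the Hecke operators of \cite{FS}; see \cite{Sch,HM}. We also use the universal property behind the spectral action \cite[\S X.1]{FS}. Exact functors on $\Perf(\X)$, and natural transformations between them, are given by their $W^I$-equivariant values on the tautological bundles $V\in\Rep({}^LG^I)$, functorially in $I$.
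\end{conv}

\subsection{The local model}
Put $S=S_\varphi$, $H=S^\circ$, $\Gamma=S/H$, $\h=\Lie H$ and
\[
\vv=\{x\in\g:\mathrm{Ad}\,\varphi(w)x=|w|x\text{ for all }w\in W\}.
\]
A power of Frobenius is central in the image of $\varphi$. Applying a suitable homomorphism $k^\times\to\mathbb Q$ to its eigenvalues gives a rational central cocharacter $z$ of $H$ acting on $\vv$ with weight $1$. Let $Y$ be the base change of
\[
\{(t,x)\in\h\times\vv:[t,x]=0\}
\]
from $k[\h]^H$ to $k[[\h]]^H$. Sending $(t,x)$ to the Weil--Deligne parameter $(\varphi\cdot\exp(t)^{\deg},x)$ induces an isomorphism of tangent complexes and stabilizers at the origin $y$. By Luna's fundamental lemma, $\wh\X=[Y/S]$. In particular $Y$ is a complete intersection. The pullback of the cotangent complex of $\X$ is
\[
\LL=[\vv^*\to\h^*\oplus\vv^*\to\h^*]
\]
in degrees $-1,0,1$, and its differentials vanish at $y$. The cover in Theorem \ref{main} is $\Y=[Y/H]$. We regard representations of $H$ as vector bundles on $\Y$. Let $\Kos$ and $\Kos_t$ be the Koszul complexes of the sections $(t,x)$ and $t$.

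Let $\D$ and $\D^\circ$ be the compact objects in the base changes of $\D(\Bun_G)$ to $\QCoh(\wh\X)$ and $\QCoh(\Y)$. Write $\iHom$ for their internal Homs, with values in $\QCoh$. Pullback and pushforward between $\D$ and $\D^\circ$ are adjoint on both sides, and each object is a summand of its image under the composite. The support of an object of $\D^\circ$ means the support in $B(G)$ of its pushforward.

Let $\m$ be the maximal ideal of $R=\wh\oo_{X,\varphi}$. Local cohomology along $\m$ embeds $\D$ in $\D(\Bun_G)$. The Bernstein centre of each block of $G_b(E)$ is finite over $X$ \cite{DHKM}. Hence $\Ext^*(A,B)$ is a finite $R$-module for all $A,B\in\D$, and $\D_\varphi$ is the category of $\m$-torsion objects of $\D$.

\subsection{Eisenstein series}
Let $\mu$ be a rational cocharacter of $H$. After conjugating $\mu$ to $\mu^+$, its centralizer is ${}^LL$ for a standard Levi subgroup $L=L_\mu$, and $\varphi$ factors through it. The constructions above for $L$ give the centralizers $H_\mu$, $\h_\mu$, $\vv_\mu$, a map $\Y_\mu\to\Y$, and categories $\D_\mu$, $\D_\mu^\circ$. Put $Z_\mu=Z(\wh L)^{W,\circ}$. The components of $\Bun_L$ grade these categories by a \emph{degree} in $X^*(Z_\mu)$. A bundle with central character $\lambda$ shifts it by $\lambda$ \cite[Lem.~5.3.2]{Zou1}. We write $\deg_\mu$ for the pairing of the degree with $\mu$.

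Let $Q^+$ be the Harder--Narasimhan parabolic of a bundle induced from a semistable $L$-bundle of slope proportional to $\mu$, and let $Q^-$ be its opposite. Let $E_\mu^\pm$ be the normalized $!$-Eisenstein functors for $Q^\pm$. They are transitive and preserve compact objects, and $E^\mp_\mu$ is left adjoint to the $!$-constant term for $Q^\pm$ \cite{HHS,Tak,HM}. For a Borel subgroup, the filtration in (1) below is due to Hamann \cite[Thm.~6.1]{Ham}.

\begin{prop}\label{eis}
\begin{enumerate}
\item Let $F$ be perfect, and let $\bigoplus_dF_d$ be the decomposition into $\mu$-weights of its restriction to the parameters of $L$. Then $F*E^\pm_\mu A$ has a finite filtration with graded pieces $E_\mu^\pm(F_d*A)$, the subobjects having the smaller values of $\pm d$. It is natural in $F$ and $A$. For Hecke operators, it is also natural for morphisms of any degree between Satake sheaves.

The filtration is compatible with tensor products, as follows. The filtrations coming from $F^j\otimes\dots\otimes F^1$, for $1\le j\le r$, underlie a natural $r$-fold filtration of $F^r*\dots*F^1*E^\pm_\mu A$. On the graded pieces of the last one, the $j$-th is given by the weights of $F^j\otimes\dots\otimes F^1$.
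\item Let $B$ be compact, and suppose that $\pm\deg_\mu A>((\pm\mu)^+,\nu_b)$ for all $b\in\supp B$. Then $\RHom(B,E_\mu^\pm A)=0=\RHom(E^\mp_\mu A,B)$.
\item Consider sheaves of a fixed degree, supported on the open part of $\Bun_L$ where the bundle associated with $\Lie Q^+/\Lie L$ has positive slopes. On these, $E^+_\mu$ and $E^-_\mu$ are fully faithful. Up to a twist and a shift, $E^+_\mu$ takes $i_{b!}$ to $i_{b!}$, and $E^-_\mu$ takes $i_{b\sharp}$ to $i_{b\sharp}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Q=Q^\pm$. A $Q$-structure on the source of a modification induces one on the target, and $\pm\deg_\mu$ of the latter is upper semicontinuous. This is the stratification by semi-infinite orbits \cite[\S VI.3]{FS}. Its strata are unions of components of the Hecke stack of $Q$-bundles. Excision gives a filtration, functorially in the kernel. By base change, its graded pieces are Eisenstein series of Hecke operators for $L$, whose kernels are the components of the constant term of the given kernel. On Satake sheaves the constant term is restriction to $\wh L$, compatibly with fusion \cite[\S VI.9]{FS}, and the normalization absorbs the twist \cite{HI}. For the $r$-fold filtration, stratify the iterated Hecke stack by the degrees of all the intermediate $Q$-structures. Convention \ref{conv} now gives (1).

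A bundle of type $b$ has no $Q^\pm$-structure with $\pm\deg_\mu>((\pm\mu)^+,\nu_b)$. This gives the first vanishing in (2), and the second follows by adjunction.

Over the open set in (3), the $Q^+$-structure is a coarsening of the Harder--Narasimhan reduction. So $\Bun_{Q^+}\to\Bun_G$ is a locally closed immersion there. The fibres of $\Bun_{Q^+}\to\Bun_L$ are classifying stacks of extensions of positive Banach--Colmez spaces. By \cite[\S V.2]{FS}, $E_\mu^+$ is then extension by zero, and $E^-_\mu$ is left adjoint to restriction.
\end{proof}

By (1), $E^\pm_\mu$ is linear over the complexes whose restriction has weight zero. It is thus linear over the functions on $X$ and, after completion, over the algebra $\oo(\Gamma)$. So it induces functors $\D_\mu\to\D$ and $\D^\circ_\mu\to\D^\circ$, for which the proposition remains true.

A \emph{standard object of degree $\lambda$} is an object $E^-_\lambda A$, where $A\in\D^\circ_\lambda$ is a summand of the pullback of a sheaf on a semistable stratum of slope $\lambda$. By (3), the pullback to $\D^\circ$ of a compact object $i_{b\sharp}\pi$ is a finite sum of standard objects with $\lambda^+=\nu_b$. Standard objects therefore detect supports. Suppose that one of degree $\lambda$ has a nonzero map to a shift of $\delta*B$, where $\delta\in\Rep(H)$. Moving $\delta$ to the source and applying (1) and (2) gives
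\begin{equation}\label{bound}
(\lambda,\lambda)\le(\text{largest weight of $\lambda$ on }\delta)+\max_{b\in\supp B}(\lambda^+,\nu_b).
\end{equation}

Fix a maximal torus $T\subseteq H$ with Lie algebra $\ft$. Call $\mu\in X^*(T)_{\mathbb Q}$ \emph{regular} if $(\alpha,\mu)\ne0$ for all nonzero weights $\alpha$ of $T$ on $\g$. Equivalently, $\varphi$ is elliptic for $L_\mu$, and then $Z_\mu=H_\mu=T$. The functors $E^\pm_\mu$ depend only on the chamber of regular elements containing $\mu$. Let $\CC\subseteq\D$ and $\CC^\circ\subseteq\D^\circ$ be the thick subcategories generated by their images, for all regular $\mu$. They are stable under the spectral action, and $\CC_\varphi=\CC\cap\D_\varphi$.

\begin{lemm}\label{elliptic}
For regular $\mu$, the category $\D^\circ_\mu$ is generated by a set $\Sigma$ of pairwise orthogonal objects $\sigma$ with $\Ext^*(\sigma,\sigma)=k[[\ft]]$. The group $X^*(T)$ acts freely on $\Sigma$, with $n(\varphi)$ orbits.
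\end{lemm}

\begin{proof}
By the proof of \cite[Lem.~3.10]{HJ}, $\D_\mu$ is a direct sum of copies of $\Perf(k[[\ft]])$. The category $\D_\mu^\circ$ consists of the modules in it over a separable algebra. So its fibre at $y$ is semisimple, with finite-dimensional graded Homs. The simple objects have no self-extensions, hence lift uniquely, and the lifts generate by Nakayama's lemma. The action of $X^*(T)$ is free because it shifts the degree. Eigensheaves are obtained from the fibre by forgetting the $T$-equivariance, so the simple ones correspond to the orbits.
\end{proof}

If the degree $\lambda$ of $\sigma\in\Sigma$ lies in the chamber of $\mu$, put $\sigma_\sharp=E^-_\lambda\sigma$ and $\sigma_!=E^+_\lambda\sigma$. Let $\iota_\sigma:\sigma_\sharp\to\sigma_!$ be the natural map. It generates $\Ext^*(\sigma_\sharp,\sigma_!)=k[[\ft]]$. If $|\nu_b|\le|\lambda|$ on $\supp B$, then the stratum of $\sigma$ has no proper specialization in $\supp B$, and composition gives
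\begin{equation}\label{topdual}
\RHom(B,\sigma_!)=\RHom_{k[[\ft]]}\bigl(\RHom(\sigma_\sharp,B),k[[\ft]]\bigr).
\end{equation}
When $T$ is trivial, Lemma \ref{elliptic} already describes $\D^\circ$. We assume $T\neq1$ wherever we let degrees tend to infinity.

\section{The Atiyah class}\label{sec:at}

\subsection{Construction}
Let $\mathrm{at}_F:F\to\LL\otimes F[1]$ be the Atiyah class of $F\in\QCoh(\X)$. The results of this section do not need (Fin).

\begin{theo}\label{atiyah}
There is a natural transformation $a_A:A\to\LL*A[1]$ on $\D(\Bun_G)$ such that, for all $F\in\QCoh(\X)$,
\[
a_{F*A}=\mathrm{at}_F*A+F*a_A .
\]
\end{theo}

\begin{proof}
Write $\Div=\Div^1$, and let $\mathcal S_V$ be the Satake sheaf of $V$. Assume at first that $G$ is split. We define a map
\[
\xi:\mathcal S_1\to\mathcal S_{\g}(1)[2]
\]
on the local Hecke stack over $\Div$. The centre of $\g$ is $X^*(G)\otimes k$. On it we take $\sum_jc_1(\chi_j)\otimes\chi^j$, for dual bases $\chi_j$ and $\chi^j$. Here $c_1(\chi)$ is the Chern class of the line bundle associated with $\chi$, restricted to the leg. For a simple factor of $\g$, the costalk of its Satake sheaf at the origin is Tate and lies in even degrees $\ge2$. It is $k(-1)$ in degree $2$, because the exponent $1$ occurs once \cite{Lus}. We take a generator. By evenness and the localization theorem, its constant term along a Borel subgroup is a nonzero class in the equivariant cohomology of a maximal torus.

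Let $V\in\Rep({}^LG^I)$, and add a leg $x_0$. The two orders of convolution give two maps
\[
\xi\star1,\ 1\star\xi:\mathcal S_{1\boxtimes V}\to\mathcal S_{\g\boxtimes V}(1)[2].
\]
Fusion identifies them away from the divisors $\Delta_i=\{x_0=x_i\}$. Their difference is thus a morphism with supports in $\bigcup_i\Delta_i$. Satake sheaves are locally acyclic over the legs, so their $!$-restriction to $\Delta_i$ is the $*$-restriction twisted by $(-1)[-2]$. They have no negative Ext groups, so the space of morphisms with these supports is discrete. Identities between such morphisms are therefore automatically coherent in $(I,V)$.

For one leg, the difference is the Gysin image of a unique map $\Omega_V:V\to\g\otimes V$. Moving $\xi$ past one factor at a time shows that, for general $I$, it is the sum of these Gysin images over $i\in I$. Restricting to $x_1=x_2$ shows that $\Omega_V$ is a derivation in $V$. Hence it is given by an invariant tensor $\Omega\in\g\otimes\g$.

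For a torus, a modification of type $\nu$ at $x_1$ twists the line bundle of $\chi$ at $x_0$ by $\oo(\pm\langle\chi,\nu\rangle\Delta_1)$. So in this case $\Omega$ is, up to sign, the tensor of coefficients of the Chern classes in $\xi$. In general, the constant term of a convolution is filtered by convolutions of constant terms. The Cartan component of $\Omega$ is therefore the tensor attached to the constant term of $\xi$. This is nonzero on every simple factor, so $\Omega$ is nondegenerate. Rescale $\xi$ so that $\Omega$ is dual to $(\,,)$. This determines $\xi$, which therefore descends when $G$ is not split. Under $\g\cong\g^*$, the map $\Omega_V$ is now the coaction of $\g$ on $V$.

Let these kernels act on $\D(\Bun_G)$, and push forward along $x_0$. We have $R\Gamma(W,\g^*(1))[2]=\LL[1]$ by \cite[\S VIII.2]{FS}, so $\xi$ gives a natural transformation $a$. The Gysin map of $\Delta_i$ becomes the map $\g^*\to\LL[1]$ which is Poincar\'e dual to evaluation $R\Gamma(W,\g)\to\g$ at $x_i$. This is the codifferential of the $i$-th evaluation map from $\X$ to $B\wh G$. The Atiyah class on $B\wh G^I$ is the coaction, and Atiyah classes are compatible with pullback. Thus $a_{V*A}-V*a_A=\mathrm{at}_V*A$, equivariantly for $W^I$ and functorially in $(I,V)$. We conclude by Convention \ref{conv} and passage to colimits.
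\end{proof}

The transformation $a$ restricts to $\D$. The separable algebra $\oo(\Gamma)$ has zero Atiyah class, so $a$ also extends to the homotopy category of $\D^\circ$, with the same Leibniz rule. Its component along $\LL\to\vv^*[1]$ is a map
\[
e_A:A\to\vv^**A[2].
\]
The same component $e_F$ of $\mathrm{at}_F$ consists of Eisenbud's cohomological operators for the complete intersection $Y$, and it vanishes on vector bundles. The first differential of $\LL$ has the component $t:\vv^*\to\vv^*$, so $t\circ e_A=0$.

By Proposition \ref{eis}(1), $a$ is a filtered map on Eisenstein series. Its graded piece of weight zero comes from a map $A\to\LL_0*A[1]$ on $\Bun_L$.

\begin{lemm}\label{degree}
For each parabolic $Q^\pm$ there is a homomorphism $\theta:X^*(Z_\mu)\to(\Lie Z_\mu)^*$ with the following property. Let $A\in\D^\circ_\mu$ have degree $\lambda$, with $\Ext^{\neq0}(A,A)=0$. Then the composite $A\to\LL_0*A[1]\to(\Lie Z_\mu)^*\otimes A$ is $\theta(\lambda)$.
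\end{lemm}

\begin{proof}
The composite is induced by a component of the constant term of $\xi$. This is a class in $H^2([\Div/L^+L],k(1))\otimes(\Lie Z_\mu)^*$. It is therefore a combination of Chern classes of characters of $L$, plus a class from $\Div$.

The latter is zero. To see this we may enlarge $E$ so that $G$ splits. The costalks of Satake sheaves are locally constant over $\operatorname{Spd}\oo_{\breve E}$ \cite[\S VI.6]{FS}. So $\xi$ and its constant term extend over the quotient of $\operatorname{Spd}\oo_{\breve E}$ by Frobenius. This quotient has no $H^2$, as $\operatorname{Spd}\oo_{\breve E}$ is acyclic.

By the hypothesis on $A$, a Chern class acts through its K\"unneth component in $H^0(\Bun_L)\otimes H^2(\Div,k(1))$. That component is proportional to the degree of the line bundle, which is linear in $\lambda$.
\end{proof}

\subsection{Completeness}
Let $\Sph$ be the derived Satake category over a geometric point of $\Div$. It acts on $\D$, preserving every thick subcategory stable under Hecke operators. By \cite{BF,Ban}, its homotopy category is monoidally equivalent to that of $\wh G$-equivariant perfect $\mathrm{Sym}(\g[-2])$-modules. The dual $g:\mathcal S_{\g}[-2]\to1$ of $\xi$ generates the augmentation ideal. Similarly, $\Perf(\wh\X)$ contains the map $g=(t,x):\h^*\oplus\vv^*\to1$.

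Both are categories of perfect modules over a commutative, evenly graded algebra, equivariant for a reductive group, with a map $g:F\to1$ from a free module. In any such category, call an object \emph{torsion} if it is supported on the zero locus of $g$.

\begin{lemm}\label{torsion}
Let $C_N$ be the cone of $g^{\otimes N}$, and let $r$ be the rank of $F$. Each map $1\to C_{N_1}\otimes\dots\otimes C_{N_r}$ factors through a torsion object. In particular, for each $N$ there is a torsion object $K$ such that every $B$ killed by $g^{\otimes N}$, in any module category, is a retract of $K*B$.
\end{lemm}

\begin{proof}
The map $1\to C_N$ vanishes on each of the $r$ open sets where a coordinate of $g$ is invertible. By Mayer--Vietoris, a product of $r$ such maps vanishes on their union. It does so equivariantly, since the group is reductive. It then factors through the local cohomology of its target, which is a filtered colimit of torsion objects. For the last claim, $B\to C_N^{\otimes r}*B$ is split injective.
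\end{proof}

Following \cite{AG}, call $B\in\D$ \emph{tempered} if a power of $\xi$ kills it. An object of $\D^\circ$ is tempered if its pushforward is. Forgetting the action of $W$, the map $\xi_B$ is $e_B$ followed by a split injection $\vv^*\to\g^*$. So $B$ is tempered exactly when $e_B$ is nilpotent, and the objects $\delta*B$ are then killed by the same power. If $K\in\Sph$ is torsion, then $K*B$ is tempered for all $B$.

\begin{prop}\label{complete}
Let $A,B\in\D$, with one of them in $\CC$. For both $\Perf(\wh\X)$ and $\Sph$, we have
\[
\RHom(A,B)=\varprojlim_{1\to K}\RHom(A,K*B),
\]
where $K$ runs over the torsion objects.
\end{prop}

\begin{proof}
Say $B\in\CC$. Both sides are derived $\m$-complete, so we may assume $B\in\CC_\varphi$. We claim that the tower $\Ext^*(A,F^{\otimes n}*B)$ is pro-zero. It suffices to take $B=E^\pm_\mu\tau$, with $\mu$ regular and integral and $\tau$ an irreducible representation. We treat the sign $+$, the other being symmetric.

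There is an $m$ such that the composite of any $m$ consecutive transition maps vanishes on the graded pieces. For $\Perf(\wh\X)$ this holds because $\tau$ is supported at $y$. For $\Sph$ it holds because, by Lemma \ref{elliptic}, there are no Ext groups of degree $>\dim T$ between objects $V*\tau$. Such a composite therefore lowers the filtration. By Proposition \ref{eis}(2), all of $\Ext^*(A,F^{\otimes n}*B)$ comes from a step of the filtration that is independent of $n$. Each filtration is finite, so the claim follows.

Thus $\Ext^*(A,B)\to\Ext^*(A,C_N*B)$ is injective for large $N$. Apply this $r$ times and use Lemma \ref{torsion}. We obtain a map $I\to1$ with torsion cone such that $\Ext^*(A,I*B)\to\Ext^*(A,B)$ is zero. The same applies with any $I'*B$ in place of $B$. So the pro-object formed by all $\RHom(A,I*B)$ is zero, as required.

If instead $A=E^+_\mu\tau$, argue with the direct system $(F^\vee)^{\otimes n}*A$. Its transition maps again lower the filtration, and the very low steps have no maps to $B$.
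\end{proof}

\begin{coro}\label{coherent}
Let $A,B\in\D^\circ$, with one of them in $\CC^\circ$, and put $\mathcal H=\iHom(A,B)$. If $\Kos\otimes\mathcal H$ has finite-dimensional cohomology, then $\mathcal H$ is coherent. If the derived fibre $\mathcal H_y$ has finite-dimensional cohomology, then $\mathcal H$ is perfect.
\end{coro}

\begin{proof}
By Proposition \ref{complete}, $\mathcal H$ is complete along $y$ as an equivariant complex. The first claim follows from coherent completeness \cite[Thm.~1.3]{AHR} of the ambient smooth stack. The second follows from the first, since every nonempty invariant closed subset of $Y$ contains $y$.
\end{proof}

In the direction of $t$ alone, no hypothesis on $A$ or $B$ is needed.

\begin{lemm}\label{tcomplete}
For all $A,B\in\D$, we have $\RHom(A,B)=\varprojlim_{1\to K}\RHom(A,K*B)$, where $K$ runs over the perfect complexes supported on $\{t=0\}$.
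\end{lemm}

\begin{proof}
Call a sheaf on $\Bun_{L_\mu}$ \emph{cuspidal} if its proper constant terms vanish. This property is preserved by the spectral action. A cuspidal sheaf lives on the basic strata, in supercuspidal blocks. The components of $t$ along $\Lie Z_\mu$ are local coordinates on the centres of these blocks. So the Koszul complex on these components turns a cuspidal sheaf into a sum of shifts of irreducible cuspidal sheaves.

Given a nonzero $\m$-torsion sheaf on $\Bun_G$, take a nonzero constant term with minimal Levi subgroup. It is cuspidal. Hence $\D_\varphi$ is generated by the objects $E^-_\mu\tau$ with $\tau$ irreducible and cuspidal.

The section $t$ defines a map $\LL[1]\to\oo$. Composing it with $a$ on $\Bun_{L_\mu}$ gives an endomorphism $\kappa$ of the identity functor. For a vector bundle $V$, the Leibniz rule says that $t$ acts on $V*\tau$ by $\kappa_{V*\tau}-\kappa_\tau$. This operator is diagonalizable, since $V*\tau$ is a sum of shifts of irreducible objects. It is also nilpotent, by Cayley--Hamilton. So $t$ kills $\tau$. The proof of Proposition \ref{complete} now applies to $E^-_\mu\tau$, with $g=t$.
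\end{proof}

\section{The fibre at a semisimple parameter}\label{sec:fibre}

From now on we assume (Fin). It passes to the Levi subgroups $L_\mu$, by Proposition \ref{eis}(3) and a central twist.

\subsection{Central characters}
For $A\in\D^\circ$, let $\ol A=\oo_y*A$, regarded as a module over the residue field $\oo_y$. Let $N(A,B)$ be the cohomology of $\iHom(A,B)_y$. It is a graded representation of $H$, and
\[
\Ext^*(\ol A,\delta*\ol B)=(\delta\otimes N(A,B))^H .
\]
We use the same notation for summands of $\ol A$ and $\ol B$. The fibre of $a_A$ consists of three equivariant maps
\[
\mathsf m:\h\to N^0(A,A),\qquad\eta:\h\oplus\vv\to N^1(A,A),\qquad e:\vv\to N^2(A,A).
\]

\begin{prop}\label{inner}
\begin{enumerate}
\item The derivative of the action of $H$ on $N(A,B)$ is $u\cdot f=[\mathsf m(u),f]$. The map $\mathsf m$ is a Lie homomorphism, and on $\delta*A$ it is the tensor product action.
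\item Up to sign, the graded commutator with $e(v)$ is the Eisenbud operator. If $\vv=0$, the graded commutator with $\eta(u)$ is contraction with $u$ on the resolution $\Kos_t$ of $\oo_y$.
\item If $A$ and $B$ are tempered, $N(A,B)$ is a Harish-Chandra bimodule of finite length over $U=U(\h)$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply the naturality of $a$ to a map $A\to(\delta\otimes\oo_y)*B$, and use Theorem \ref{atiyah}. The commutator with $a$ is then the action of $\mathrm{at}_{\delta\otimes\oo_y}$. Its components are the coaction on $\delta$, the linear part of the differential in a minimal resolution of $\oo_y$, and the Eisenbud operators. This gives (1) and (2).

In (3), the Tate resolution of $\oo_y$ makes $\iHom(A,B)_y$ a dg module over $\mathrm{Sym}(\vv[-2])$. By (2), a power of the augmentation ideal kills its cohomology. This ring has finite global dimension, so a higher power kills the module itself. By Lemma \ref{torsion}, the module is built from finitely many twists of its Koszul complex, which is a twist of $\Kos\otimes\iHom(A,B)$. The isotypic components of the latter are the complexes $\RHom(\delta*A,\Kos*B)$, and these are finite-dimensional. So $N(A,B)$ has finite multiplicities. The centre $Z$ of $U$ acts on it through the finite-dimensional algebra $N(B,B)^H$. Such a bimodule has finite length \cite[\S5]{BG}.
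\end{proof}

Hence the fibre of a tempered object is a finite sum of components, indexed by generalized central characters $\chi\in\ft^*$ up to the Weyl group. Components with different characters are orthogonal. Let $\delta_\lambda$ be the irreducible representation of $H$ of highest weight $\lambda$. Its central character is $\lambda+\rho$. We use the following facts from \cite{BG,Jan}.
\begin{itemize}
\item[(U1)] If $J$ has generalized central character $\chi$, those of $\delta\otimes J$ have the form $\chi+\nu$ for weights $\nu$ of $\delta$. If $J\ne0$, $\chi$ has dominant real part and $\delta=\delta_\nu$, then $\chi+\nu$ occurs.
\item[(U2)] The annihilator of $\delta_\lambda$ is the only maximal ideal of $U$ with central character $\lambda+\rho$.
\item[(U3)] A simple Harish-Chandra bimodule with regular integral left central character is finite-dimensional if it is killed by translation to every wall.
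\end{itemize}

The next lemma is the main use of (Fin).

\begin{lemm}\label{growth}
For each $N$ there is a constant $C$ with the following property. If $B\in\D$ is killed by $\xi^N$ and $|\nu_b|\le r$ on $\supp B$, then every central character of $\ol B$ has norm at most $r+C$.
\end{lemm}

\begin{proof}
Given $b$, write $\nu_b=\nu_{b_0}+\omega$. Here $b_0$ lies in a fixed finite set, $\nu_{b_0}$ has the same centralizer as $\nu_b$, and $\omega$ is a $W$-invariant dominant weight, central in this centralizer, that translates $b_0$ to $b$. Let $V$ have highest weight $\omega$, and let $\pi_0$ be a compact object on the stratum $b_0$.

By \eqref{bound}, every point of $\supp(V*i_{b_0\sharp}\pi_0)$ other than $b$ has norm less than $|\nu_b|$. To compute the stalk at $b$, move $V$ to the source $i_{b\sharp}\pi$. By Proposition \ref{eis}(2), only the extreme graded piece contributes. So the stalk is the translate $\omega*\pi_0$, and translation is an equivalence between the two strata.

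By (Fin), a single object $A_0\in\D$ generates all the $i_{b_0\sharp}\pi_0$. Induction on $|\nu_b|$ shows that $B$ lies in the thick subcategory generated by objects $V*A_0$ with $|\omega|\le r+O(1)$. By Lemma \ref{torsion}, $B$ is a retract of $K*B$, for a torsion object $K\in\Sph$ depending only on $N$. So we may replace $A_0$ by the tempered object $K*A_0$. Now apply (U1).
\end{proof}

\begin{lemm}\label{top}
Let $B\in\D^\circ$ be tempered with $\ol B\neq0$, and let $\mu\neq0$ be a dominant weight of $H$. For each $n$, choose a standard object with a nonzero map to a shift of $\delta_{n\mu}*B$, whose degree $\lambda_n$ is $H$-dominant and of maximal norm. Then $\lambda_n/n\to\mu$.
\end{lemm}

\begin{proof}
By (U1) and Lemma \ref{growth}, $|\lambda_n|\ge n|\mu|-O(1)$. By \eqref{bound}, $|\lambda_n|\le n(\lambda_n,\mu)/|\lambda_n|+O(1)$.
\end{proof}

\subsection{The smooth case}

\begin{setup}
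In this subsection $\vv=0$. Then every object is tempered, and $\oo_y=\Kos_t$ is perfect. Let $\F$ be the category of summands of the objects $\ol A$. The underlying object of any member of $\F$ lies in $\D^\circ$.

We say that a statement holds for \emph{deep} $\sigma$ if, for each $\epsilon>0$, it holds whenever the degree $\lambda$ of $\sigma$ is large enough and $|(\alpha,\lambda)|\ge\epsilon|\lambda|$ for all nonzero weights $\alpha$ of $T$ on $\g$. Positive roots of $H$ are chosen so that $\lambda$ is dominant.
\end{setup}

\begin{lemm}\label{small}
Fix a finite set of irreducible representations of $H$. For deep $\sigma$, in these isotypic components,
\[
N(\sigma_\sharp,\sigma_!)=\Ind_T^H\textstyle\bigwedge^\bullet(\h/\ft)^*,
\]
with $\bigwedge^i$ in degree $-i$, and the commutator with $\eta(u)$ is contraction. If $\sigma'\neq\sigma$ has the same degree, then $N(\sigma_\sharp,\sigma'_!)^H=0$.
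\end{lemm}

\begin{proof}
For fixed $\delta$, the object $\delta*\sigma_!$ is filtered by the $(\nu*\sigma)_!$, where $\nu$ runs over the weights of $\delta$. Only $\nu=0$ lies on the stratum of $\sigma$. So $\Ext^*(\sigma_\sharp,\delta*\sigma_!)=\delta^T\otimes k[[\ft]]$, naturally for maps of vector bundles. Apply this to the terms of $\delta\otimes\Kos_t$. The differential is contraction with $t\in\ft$, and the cohomology is $(\delta\otimes\bigwedge^\bullet(\h/\ft)^*)^T$. For $\sigma'$, all the terms vanish.
\end{proof}

In particular $\ol\iota_\sigma$ spans the invariants of degree zero. So $Z$ acts on it by a character $\chi_\sigma$.

\begin{lemm}\label{character}
For deep $\sigma$ of degree $\lambda$, we have $\chi_\sigma=\lambda+\rho$.
\end{lemm}

\begin{proof}
The weight zero part of $\LL=[\h^*\to\h^*]$ has zero differential on $\ft$. So $a\circ\iota_\sigma$ comes from a unique map $\gamma:\sigma_\sharp\to\h^**\sigma_!$, and the fibre of $\gamma$ is $u\mapsto\mathsf m(u)\ol\iota_\sigma$. By Lemma \ref{degree}, $\gamma$ is the constant $\theta(\lambda)\in\ft^*\otimes k[[\ft]]$.

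Let $\nu$ be a weight in a small closed cone around $\lambda$. Put $\delta=\delta_\nu$ and $\sigma'=\nu*\sigma$. The object $\delta^**\sigma'_\sharp$ has the quotient $\sigma_\sharp$, and its other graded pieces have larger $\deg_\lambda$. For $B=\sigma_\sharp$ or $\sigma_!$, Proposition \ref{eis}(2) gives
\begin{equation}\label{move}
\Ext^*(\sigma'_\sharp,\delta*B)=\Ext^*(\sigma_\sharp,B)=k[[\ft]].
\end{equation}
Let $i:\sigma'_\sharp\to\delta*\sigma_\sharp$ correspond to $1$. By \eqref{bound}, the support of $\delta*\sigma_!$ has norm at most $|\lambda+\nu|$. So \eqref{topdual} gives a map $j:\delta*\sigma_!\to\sigma'_!$ with
\begin{equation}\label{factor}
j\circ(\delta*\iota_\sigma)\circ i=\iota_{\sigma'}.
\end{equation}

Let $\mathrm{act}:\delta\otimes\h^*\to\delta$ be the action, via $(\,,)$. We claim that
\[
\mathrm{act}\circ(\delta*\gamma)\circ i=(\nu,\theta(\lambda))\,(\delta*\iota_\sigma)\circ i .
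\]
The differentials of invariant polynomials span $\ft^*$ generically. So a nonzero multiple of $\gamma$ is a $k[[\ft]]$-linear combination of maps $P(t)\circ\iota_\sigma$, with $P:\h\to\h^*$ equivariant. The endomorphism $P(t)$ of the bundle $\delta$ acts on \eqref{move} through the extreme graded piece, that is, by $(\nu,P(t))$. The claim follows because \eqref{move} is torsion free.

On fibres, $\mathrm{act}\circ(\delta*\gamma)$ is $\sum_r u_r\otimes\mathsf m(u^r)$ composed with $\delta*\ol\iota_\sigma$, for dual bases $u_r$, $u^r$. Twice this sum is the Casimir operator of the tensor product minus those of the two factors. With \eqref{factor}, we obtain
\begin{equation}\label{casimir}
(\chi_{\sigma'},\chi_{\sigma'})-(\chi_\sigma,\chi_\sigma)=(\nu,\nu)+2(\nu,\theta(\lambda)+\rho).
\end{equation}
Compare one step $\nu_1+\nu_2$ with two steps $\nu_1$, $\nu_2$. This gives $(\theta(\nu_1),\nu_2)=(\nu_1,\nu_2)$, so $\theta$ is the identity.

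By \eqref{factor} and (U1), $\chi_{\sigma'}$ is conjugate to $w\chi_\sigma+\nu-\beta$. Here $w$ is in the Weyl group, $\beta$ is a sum of positive roots, and $\nu-\beta$ is dominant. By \eqref{casimir}, $(\beta,\nu)\le|\nu|^2-|\nu-\beta|^2=O(|\nu|)$. So $\beta$ stays bounded as $\nu$ varies, and one pair $(w,\beta)$ works for a Zariski dense set of $\nu$. For this pair, \eqref{casimir} is an identity in $\nu$. Its linear term gives $w\chi_\sigma=\lambda+\rho+\beta$. Its constant term then gives $2(\lambda+\rho,\beta)+(\beta,\beta)=0$, so $\beta=0$.
\end{proof}

\begin{lemm}\label{M}
For deep $\sigma$, the map $\ol\iota_\sigma$ identifies the components of $\ol{\sigma_\sharp}$ and $\ol{\sigma_!}$ of character $\lambda+\rho$. This common component $M_\sigma$ satisfies $\Ext^*(M_\sigma,M_\sigma)=k$.
\end{lemm}

\begin{proof}
Consider the standard objects whose degree satisfies $\lambda'^+\le\lambda^+$ and whose fibre has a nonzero component of character $\lambda+\rho$. The object $\sigma_\sharp$ is one of them. Choose one with $\lambda'$ dominant for $H$ and of minimal norm. By Lemma \ref{growth}, $|\lambda'|\ge|\lambda|-O(1)$. Hence
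\[
|\lambda^+-\lambda'^+|^2\le|\lambda|^2-|\lambda'|^2=O(|\lambda|).
\]
So $\lambda'$ is regular, and we may take the object to be $\sigma'_\sharp$ with $\sigma'$ deep. The cone of $\iota_{\sigma'}$ is built from standard objects of smaller degree. By minimality, $\ol\iota_{\sigma'}$ is an isomorphism on the nonzero components of character $\lambda+\rho$. Lemma \ref{character} gives $\lambda'=\lambda$. Thus $\sigma_\sharp$ is itself minimal, and the first claim follows.

View $f\in\Ext^*(M_\sigma,M_\sigma)$ as an element of $N(\sigma_\sharp,\sigma_!)^H$. It is a multiple of $\ol\iota_\sigma$ on both sides. By Lemma \ref{small}, $\eta(u)\ol\iota_\sigma=0=\ol\iota_\sigma\eta(u)$, since these have degree $1$. So all contractions kill $f$. By the same lemma $f$ has degree $0$, and is a scalar multiple of $\ol\iota_\sigma$.
\end{proof}

\begin{lemm}\label{summand}
For every nonzero $J\in\F$ there are $\delta$ and a deep $\sigma$ such that $M_\sigma$ is a summand of a shift of $\delta*J$. The degree of $\sigma$ may be taken in any given chamber.
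\end{lemm}

\begin{proof}
By Lemma \ref{top} we may replace $J$ by some $\delta*J$, so that \eqref{topdual} applies to $J$ and a deep $\sigma$ with $\RHom(\sigma_\sharp,J)\ne0$. This complex has cohomology of finite length over $k[[\ft]]$. By local duality there is a map $J\to\sigma_![m]$ such that $\RHom(\sigma_\sharp,J)\to k[[\ft]][m]$ is nonzero on local cohomology.

Forgetting the $\oo_y$-module structure has the right adjoint $B\mapsto\ol B[-\dim\h]$. So our map factors through a map in $\F$ from $J$ to a shift of $\ol{\sigma_!}$, which is nonzero on $\Ext^*(\sigma_\sharp,-)$. Let $I\subseteq N(\sigma_\sharp,\sigma_!)$ be the span of the elements that factor through $J$. We have shown that $I^H\neq0$.

The space $I$ is stable under composition on both sides, hence under contractions. By Lemma \ref{small}, it contains a nonzero element $f$ of degree $0$ whose types occur in $\bigwedge^\bullet\h$. By (U2) and Lemma \ref{character}, $U\ol\iota_\sigma$ has a unique maximal subbimodule, with quotient $\End(\delta_\lambda)$. For deep $\lambda$, a fixed type $\delta$ has multiplicity $\dim\delta^T$ in $\End(\delta_\lambda)$. This is also its multiplicity in $N^0(\sigma_\sharp,\sigma_!)$. Hence $f$ lies in $U\ol\iota_\sigma$, outside the maximal subbimodule. Therefore $\ol\iota_\sigma\in I$, and Lemma \ref{M} finishes the proof.
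\end{proof}

\begin{lemm}\label{wall}
Let $J$ be a Harish-Chandra bimodule of finite length with singular integral left generalized central character. Then $\delta\otimes J$ has no nonzero summand on which $Z$ acts on the left by a regular character.
\end{lemm}

\begin{proof}
Let $J'$ be such a summand, and assume it indecomposable. By the classification in \cite[Thm.~3.3]{BG}, an indecomposable projective functor from a singular to a regular block is a summand of its composite with some wall-crossing functor. So $J'$ is a summand of $T^{\mathrm{out}}J''$, for the translation out of a single wall.

Let $\wh Z$ and $\wh Z_s$ be the completions of $Z$ at the regular character and on the wall. By \cite[\S3]{BeGi}, $T^{\mathrm{on}}T^{\mathrm{out}}J''=\wh Z\otimes_{\wh Z_s}J''$, compatibly with $\wh Z$. Write $\wh Z=\wh Z_s\oplus\wh Z_s\alpha$, with $\alpha$ in the maximal ideal and $\alpha^2\in\wh Z_s$. Define a $\wh Z_s$-linear operator by $\partial(1)=0$ and $\partial(\alpha)=1$. Then $\alpha\partial+\partial\alpha=1$, so a $\wh Z$-linear summand killed by $\alpha$ is zero. Thus $T^{\mathrm{on}}J'=0$. By adjunction $\Hom(J',T^{\mathrm{out}}J'')=0$, so $J'=0$.
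\end{proof}

\begin{theo}\label{semisimple}
If $\vv=0$, there are objects $M_1,\dots,M_{n(\varphi)}\in\F$ with $N(M_i,M_i)=k$ and $N(M_i,M_j)=0$ for $i\neq j$. Every object of $\F$ is a direct sum of shifts of objects $\delta*M_i$. For deep $\sigma$ in a fixed chamber and in the $i$-th orbit, $M_\sigma=\delta_\lambda*M_i$.
\end{theo}

\begin{proof}
Let $J\in\F$ be indecomposable, with character $\chi$. By Lemma \ref{summand} and (U1), $\chi\in\rho+X^*(T)$. Moreover $N(M_\sigma,M_\sigma)$ is a summand of $\delta\otimes N(M_\sigma,J)$, and $Z$ acts on it by a regular character, by Lemma \ref{M}. So $\chi$ is regular, by Lemma \ref{wall}. This applies to all summands of all $\delta*J$. By (U3), $N(J,J)$ is finite-dimensional.

Write $\chi=\nu+\rho$ with $\nu$ dominant. The image of $U$ in $N(J,J)$ is then $\End(\delta_\nu)$, and its centralizer is $N(J,J)^H$. Hence $J=\delta_\nu*J^0$, where $J^0$ is the component of $\delta_\nu^**J$ of character $\rho$, and $N(J^0,J^0)=N(J,J)^H$. In particular $\delta*J^0$ is indecomposable for every irreducible $\delta$, and $N(M^0_\sigma,M^0_\sigma)=k$. By Lemma \ref{summand} and Krull--Schmidt, $J^0$ is a shift of some $M_\sigma^0$.

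By \eqref{factor}, $M^0_\sigma$ depends only on the orbit of $\sigma$. Two different orbits have deep members of the same degree. The last sentence of Lemma \ref{small} then gives the orthogonality.
\end{proof}

\section{Coherent sheaves}\label{sec:coh}

We now allow $\vv$ to be arbitrary.

\subsection{The functor}

\begin{prop}\label{structure}
There are tempered objects $\PP_1,\dots,\PP_{n(\varphi)}\in\CC^\circ$ with $\iEnd(\PP_i)=\oo$ and $\iHom(\PP_i,\PP_j)=0$ for $i\neq j$.
\end{prop}

\begin{proof}
Suppose first that $\vv=0$. Let $A=\sigma_\sharp$, with $\sigma$ deep in the $i$-th orbit. By Theorem \ref{semisimple} and Corollary \ref{coherent}, $\iEnd(A)$ is perfect. Its fibre is a product of graded matrix algebras, with simple modules the nonzero $N(A,M_j)$. These modules have no self-extensions, so they lift to all infinitesimal neighbourhoods of $y$. By coherent completeness they lift to $\iEnd(A)$-modules $F_j$ that are perfect over $\oo$. The map $\iEnd(A)\to\prod_j\iEnd(F_j^\vee)$ is an isomorphism at $y$, hence everywhere.

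Since $\Ext^*(A,A)=k[[\ft]]$ is a domain, only $F=F_i$ is nonzero. Over the generic point of $\operatorname{Spec}k[[\h]]^H$, the stack $\Y$ is a gerbe for a torus, and $F$ is nonzero and indecomposable. It therefore lies in a single degree there, so its rank is nonzero. The trace splits off $\oo$ from $F\otimes F^\vee$. As $\iEnd(F*A)=\iEnd(F\otimes F^\vee)$, we get a summand $\PP_i$ of $F*A$ with fibre $M_i$. Corollary \ref{coherent} gives the required Homs. Note that $\PP_i$ has degree zero, since $M_\sigma=\delta_\lambda*M_i$.

In general, take $\mu$ generic in the centre of $H$ and close to $z$. Then $H_\mu=H$, $Z_\mu=Z(H)^\circ$, and $\mu$ has positive weights on $\vv$. Let $\PP^L_i\in\D^\circ_\mu$ be the objects just constructed, and put
\[
\PP_i=E^-_\mu\PP_i^L .
\]
By Proposition \ref{eis}(1), $E^-_\mu$ commutes with the action of perfect complexes on $[\h/H]$ that have a single $Z_\mu$-weight. Twisting by a large multiple of the character $\mu$ moves any finite set of objects into the range of Proposition \ref{eis}(3). It follows that $E^-_\mu$ is fully faithful in each degree. By part (2) of that proposition, $\RHom(E^-_\mu A,E^-_\mu A')=0$ when $\deg_\mu A>\deg_\mu A'$.

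We have $\oo_y=\Kos_t\otimes\oo_{\{x=0\}}$, and the ideal of $\{x=0\}$ is resolved by representations of negative $\mu$-weight. For $\delta$ trivial on $Z_\mu$, we deduce that
\[
\RHom(\delta*\PP_i,\oo_y*\PP_j)=\RHom(\delta*\PP_i^L,\Kos_t*\PP_j^L).
\]
So $N(\PP_i,\PP_j)^{Z_\mu}$ is $k$ if $i=j$, and zero otherwise. For $u\in\Lie Z_\mu$, the element $\mathsf m(u)\in N(\PP_i,\PP_i)^{Z_\mu}$ is computed on the graded piece of weight zero. By Lemma \ref{degree} it is $\langle\theta(0),u\rangle=0$. By Proposition \ref{inner}(1), $Z_\mu$ then acts trivially on all of $N(\PP_i,\PP_j)$. We conclude by Corollary \ref{coherent}. Finally $e_{\PP_i}\in H^2(\Y,\vv^*)=0$, so $\PP_i$ is tempered.
\end{proof}

Put $c_i=\iHom(\PP_i,-)$. The functors $F\mapsto F*\PP_i$ are fully faithful, with orthogonal images. For $B\in\D^\circ$, let $B'$ be the cone of $\bigoplus_ic_i(B)*\PP_i\to B$. Then $c_i(B')=0$ for all $i$.

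\begin{prop}\label{generate}
If $B\in\D^\circ$ is tempered, then each $c_i(B)$ is perfect and $\ol{B'}=0$. If moreover $B\in\CC^\circ$, then $B'=0$.
\end{prop}

\begin{proof}
On $N(\PP_i,B)$, the right action of $U$ is by a character, and the left action has finitely many central characters. So only finitely many types occur. By Proposition \ref{inner}(3) and Corollary \ref{coherent}, $c_i(B)$ is perfect. Hence $B'$ is compact and tempered. If $\vv=0$, Theorem \ref{semisimple} gives $\ol{B'}=0$.

In general, suppose $\ol{B'}\ne0$. Apply Lemma \ref{top} to $\Kos_t*B'$ and a multiple of the cocharacter $\mu$ above. By transitivity, a standard object whose degree is close to the ray of $\mu$ lies in the image of $E^-_\mu$. So there is an $A\in\D_\mu^\circ$ with
\[
\RHom(E^-_\mu(\Kos_t^\vee*A),B')\neq0 .
\]
By the case already treated, $\Kos_t^\vee*A$ is built from objects $\delta*\PP_i^L$. This contradicts $c_i(B')=0$.

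If $B\in\CC^\circ$, then $B'\in\CC^\circ$ is killed by all torsion perfect complexes. Proposition \ref{complete} gives $\End(B')=0$.
\end{proof}

The tempered objects of $\CC^\circ$ thus form a product of $n(\varphi)$ copies of $\Perf(\Y)$. The group $\Gamma$ permutes the $\PP_i$ up to twists by characters and shifts. An element fixing $i$ causes no shift, since it has finite order. Choose one $i$ in each orbit, and let $\PP\in\CC$ be the pushforward of the sum of these $\PP_i$. Then
\[
\A=\iEnd(\PP)
\]
has the form described in Theorem \ref{main}. Let $c=\iHom(\PP,-)$, with values in right $\A$-modules. It is linear for the spectral action, and on $\Y$ it is Morita equivalent to $(c_i)_i$. For $A\in\D$ we again write $A'$ for the cone of the counit.

\begin{theo}\label{precise}
\begin{enumerate}
\item The functor $c$ takes $\D$ to $\Coh(\wh\X,\A)$.
\item For $A\in\D$ and $B\in\CC$, we have $\RHom(A,B)=\RHom_\A(cA,cB)$.
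\item If $A\in\D$ and $cA=0$, then $A$ is orthogonal to $\CC$ on both sides.
\end{enumerate}
\end{theo}

\begin{proof}
The objects $\delta*\Kos^\vee*\PP$ are killed by a power of $\xi$ that is independent of $\delta$. By Lemma \ref{torsion}, there is a torsion object $K\in\Sph$ such that each isotypic component of $\Kos\otimes cA$ is a retract of the same component of $\Kos\otimes c(K*A)$. The latter complex is finite-dimensional, by Proposition \ref{generate}. Corollary \ref{coherent} gives (1).

Part (2) says that $\RHom(A',B)=0$. If $A$ is tempered, then $A'$ is compact with zero fibre, and we use Proposition \ref{complete} for $\Perf(\wh\X)$. In general, the same proposition for $\Sph$ gives $B=\varprojlim K*B$ in $\Ind\D$. So it suffices to show that $\RHom(K^\vee*A',B)=0$ for torsion $K$. The category $\Sph$ preserves the subcategory generated by the twists of $\PP$, and also its right orthogonal. Hence $K^\vee*A'=(K^\vee*A)'$, and $K^\vee*A$ is tempered.

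In (3), one direction follows from (2). For the other, let $B\in\CC$. Then $\RHom(B,A)=\varprojlim\RHom(K^\vee*B,A)$. Each $K^\vee*B$ is built from twists of $\PP$, by Proposition \ref{generate}, so all the terms vanish.
\end{proof}

\subsection{Essential surjectivity}
We first find objects with large singular support. Recall from \cite{AB,AG} how this is computed for a complete intersection $\{f=0\}$ in a regular scheme. A nonzero covector $\zeta$ at a point lies outside the singular support of $F$ exactly when $F$ is perfect there over the hypersurface $\{\langle\zeta,f\rangle=0\}$.

\begin{prop}\label{support}
For each $i$ and each $x\in\vv$ there is an $A\in\CC^\circ$ such that the singular support of $c_i(A)$ contains every covector at $(0,x)$.
\end{prop}

\begin{proof}
Complete $x$ to an $\mathfrak{sl}_2$-triple with neutral element $h\in\h$. After conjugating, $h$ is a cocharacter of $T$. Put $\mu=h/2-z$, so that $x\in\vv_\mu$. Let $\mu_0$ be a regular element very close to $\mu+\epsilon z$, for small $\epsilon>0$.

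Lemma \ref{top}, applied to $\PP_i$, gives a deep $\sigma$ in the chamber of $\mu_0$ such that $A=\sigma_\sharp$ has a nonzero map to a shifted twist of $\PP_i$. Put $F=c_i(A)$. By Theorem \ref{precise}(2), $F\neq0$ and $\Ext^*(F,F)=k[[\ft]]$. By transitivity $A=E^-_\mu A_L$ for some $A_L\in\D^\circ_\mu$. In particular $R_\mu=k[[\h_\mu]]^{H_\mu}$ acts on $A$.

\medskip
\emph{Step 1. Near $x$, the support of $F$ lies over the orbit $Hx$.}
Let $V\in\Rep(\wh G)$, let $m$ be the largest weight of $h$ on $V$, and let $V^{(j)}$ be the weight spaces of $z$. The universal element of $\vv$ gives maps of bundles $\mathbf x^r:V^{(j)}\to V^{(j+r)}$. The $\mu$-weights of the source are at least $-m/2-j$. Those of the target are at most $m/2-j-r$. The map $\mathbf x^r*A$ is filtered, and the subobjects have the larger weights. So it vanishes for $r>m$.

Thus $x'^{\,m+1}=0$ on $V$ for every $(t',x')$ in the support of $F$. As $V$ is arbitrary, the neutral element of $x'$ is at most $h$ in the dominance order. If $x\in\ol{Hx'}$, the reverse inequality also holds, and $x'$ is $\wh G$-conjugate to $x$. The $H$-orbits in $\wh Gx\cap\vv$ are open, because $[\g,x]\cap\vv=[\h,x]$. So $x'\in Hx$. There are finitely many $H$-orbits in $\vv$, which proves Step 1.

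\medskip
\emph{Step 2. The complex $F$ has nonzero Euler characteristic at the generic point of $Y_x=\{(t',x')\in Y:x'\in Hx\}$.}
Let $d\in R_\mu$ be the determinant of $t$ on $(\h\oplus\vv)/(\h_\mu\oplus\vv_\mu)$. The open substack $\mathfrak U=\{d\neq0\}$ of $\Y_\mu$ is connected, and it is \'etale over $\Y$. Moreover $R_\mu[1/d]$ is \'etale over $k[[\h]]^H$. The ring $R_\mu$ acts on $F|_{\mathfrak U}$ both through $A$ and through $\mathfrak U$. Let $F^\circ$ be the summand on which the two actions agree.

We first show that $F^\circ$ is perfect. Consider the filtration of $\vv^**A$. Its piece of weight zero is built from objects $(\nu*\sigma)_\sharp$ with $(\nu,\mu_0)<0$, so it receives no maps from shifts of $A$. On the other pieces, $t$ is invertible once $d$ is inverted. Since $t\circ e_A=0$, a power of $d$ kills $e_A$. Theorem \ref{atiyah}, applied to $F*\PP_i\to A$, gives $e_F=c_i(e_A)$. So the Eisenbud operators vanish on $F^\circ$, and $F^\circ$ is perfect.

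Its rank is therefore constant. At the generic point of $\{x'=0\}$, the complex $F$ lies in one degree, as in the proof of Proposition \ref{structure}. The fraction field of $R_\mu$ acts on it there, so $F^\circ$ is nonzero. Hence the rank is nonzero.

Now consider the point $y'=(s\mu,x)$ over $k((s))$. It lies in $\mathfrak U$ and on $Y_x$. It is a smooth point of $Y$, because $[\h_\mu,x]=\vv_\mu$. It remains to show that $F=F^\circ$ at $y'$. The eigenvalues of $R_\mu$ on the fibre of $F$ at $y'$ are points $\tau=s\,w\mu$, with $w$ in the Weyl group of $H$. We must show that $w\mu=\mu$.

Take $V$ irreducible, with extreme weight a positive multiple $lh$ of $h$. In Step 1 take $r=m$, and let $V^{(j)}$ contain the line of lowest $h$-weight. Then $\mathbf x^m*A$ factors through the subobject given by the line of highest $h$-weight. On this subobject $t$ acts by the element $\tau\mapsto l(h,\tau)$ of $R_\mu$. Hence
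\[
(t-l(h,\tau))\circ\mathbf x^m=0\quad\text{on }V^{(j)}\otimes F .
\]
At $y'$ the map $x^m$ is nonzero, and $t$ acts on its image by $l(h,s\mu)$. So $(h,w\mu)=(h,\mu)$. Also $(z,w\mu)=(z,\mu)$, as $z$ is central. Thus $(\mu,w\mu)=(\mu,\mu)$, and $w\mu=\mu$.

\medskip
\emph{Step 3. Conclusion.}
Choose a complement $\vv'$ to $[\h,x]$ in $\vv$, and restrict $F$ to the slice where $x'\in x+\vv'$. Near $(0,x)$, this slice is the zero locus of $f(t,v)=[t,x+v]\in\vv'$ in the regular scheme
\[
P=\{(t,v)\in\h\times\vv':[t,x+v]\in\vv'\}.
\]
It contains $Z_1=\{v=0\}$ and $Z_2=\{t=0\}$, and these meet transversally in $P$ at one point. By Steps 1 and 2, $F$ is supported on $Z_1$ with nonzero multiplicity. So $F\otimes^L_{\oo_P}\oo_{Z_2}$ has nonzero Euler characteristic.

Suppose $F$ were perfect over a hypersurface $P_\zeta=\{\langle\zeta,f\rangle=0\}$. Then $F\otimes^L_{\oo_{P_\zeta}}\oo_{Z_2}$ would have finite length. As $Z_2\subseteq P_\zeta$, the tensor product over $\oo_P$ is an extension of this complex by its shift by $1$. Its Euler characteristic would then be zero, a contradiction.
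\end{proof}

\begin{coro}\label{tzero}
Every object of $\Coh(\wh\X,\A)$ supported on $\{t=0\}$ lies in $c(\CC_\varphi)$.
\end{coro}

\begin{proof}
The image is thick, by Theorem \ref{precise}(2), so we may work on $\Y$ and with one factor $i$. Tensor the objects of Proposition \ref{support} with the Koszul complex on generators of $\m$. This does not change their singular supports over $\{t=0\}$. Over a complete intersection, a coherent complex lies in the thick subcategory generated by any family whose singular supports cover its own \cite{Ste}. Passing to right orthogonals gives the equivariant version, with twists by $\Rep(H)$ allowed.
\end{proof}

It remains to let $t$ be a nonzero nilpotent element.

\begin{theo}\label{surjective}
For each $\mathcal N\in\Coh(\wh\X,\A)_\varphi$ there is a $B\in\D_\varphi$ with $cB=\mathcal N$ and $\RHom(A,B)=\RHom_\A(cA,\mathcal N)$ for all $A\in\D$. It is orthogonal to the kernel of $c$ on both sides.
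\end{theo}

\begin{proof}
Let $B\in\Ind\D$ represent $A\mapsto\RHom_\A(cA,\mathcal N)$. Then $cB=\mathcal N$.

Each of these complexes has finite-dimensional total cohomology. Indeed, the sum of the local Ext sheaves is finitely generated over the Eisenbud operators \cite{AB}. It is supported on the variety of covectors $(t,x,\zeta)$ over $\varphi$, and we need the invariant functions on this variety to be constant. The elements $t$, $x$, $\zeta$ are commuting nilpotents in $\g$, and their span is normalized by $\varphi(W)$. If the orbit is closed, they generate a reductive group together with $\varphi(W)$, so they vanish. By (Fin), we therefore have $B\in\D_\varphi$ as soon as $B$ has finite support.

Let $I$ be the fibre of $1\to\Kos_t^\vee$, and let $K_n$ be the cone of $I^{\otimes n}\to1$. By Corollary \ref{tzero} and Theorem \ref{precise}(2), each $K_n*B$ lies in $\CC_\varphi$. By coherent completeness of $\mathcal N$, we have $B=\varprojlim K_n*B$. Fix a cocharacter $\mu$ of $H$. We claim that
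\begin{equation}\label{vanish}
\RHom(E^-_\mu A,B)=0\quad\text{whenever $\deg_\mu A$ is large enough.}
\end{equation}

Let $\Kos^L_t$ be the Koszul complex of $t\in\h_\mu$. Choose $m$ such that, for $J=(I^\vee)^{\otimes m}$, the map $1\to J_0$ vanishes after tensoring with $\Kos^L_t$. By Proposition \ref{eis}(2), there is a $d_0$ such that $\RHom(E^-_\mu A,K_m*B)=0$ for $\deg_\mu A\ge d_0$.

Suppose first that $\deg_\mu A\geq d_0$ and $A=\Kos^L_t*A_1$. Use the $r$-fold filtration of Proposition \ref{eis}(1). Let $B_r$ be the subobject of $J^{\otimes r}*E^-_\mu A$ on which, for every $j\le r$, the first $j$ factors have total weight at least $j$. The map $B_r\to J*B_r$ respects the filtration by total weight, and its source has weights $\ge r$. In weight $r$ it vanishes, by the choice of $m$. So it factors through $B_{r+1}$.

The object $B_r$ is built from Eisenstein series with $\deg_\mu\ge d_0+r$. Hence any map from $B_r$ to a shift of $B$ extends to $J*B_r$, and so factors through $B_{r+1}$. A map from $B_0=E^-_\mu A$ thus factors through every $B_r$. It therefore dies in every $K_n*B$. As the Ext groups involved are finite-dimensional, it is zero.

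For general $A$ with $\deg_\mu A\ge d_0$, this proves \eqref{vanish} for the local cohomology of $A$ along $\{t=0\}$. The cone of its map to $A$ is killed by every $(K_n^\vee)_d$. The Eisenstein series of that cone is then killed by every $K_n^\vee$, so it has no maps to $B$. This proves \eqref{vanish}.

The weights of $T$ on $\g$ cut $X^*(T)_{\mathbb Q}$ into finitely many facets. By transitivity, a standard object of degree $\lambda$ lies in the image of $E^-_\mu$ for each $\mu$ in the closure of the facet of $\lambda$. Apply \eqref{vanish} to a finite set of generators of each closed facet. We find that $B$ has finite support.

Finally, let $cA=0$. Then $\RHom(A,B)=0$ by definition. For $K$ supported on $\{t=0\}$ we have $K^\vee*B\in\CC$. So $\RHom(B,A)=0$, by Lemma \ref{tcomplete} and Theorem \ref{precise}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The objects $B$ of Theorem \ref{surjective} form a full subcategory, which $c$ identifies with $\Coh(\wh\X,\A)_\varphi$. It contains $\CC_\varphi$, by Theorem \ref{precise}(2). Let $\D'_\varphi$ be the kernel of $c$ in $\D_\varphi$. Each $A\in\D_\varphi$ maps to the object attached to $cA$, with fibre in $\D'_\varphi$. The two subcategories are orthogonal, so this triangle splits.
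\end{proof}

\section{Some consequences}\label{sec:cons}

We keep the hypothesis (Fin).

\subsection{Local shtukas and eigensheaves}

\begin{proof}[Proof of Theorem \ref{shtukas}]
The representation $\pi$ is a quotient of a representation $\Pi$ induced from its supercuspidal support. On semistable strata, Eisenstein series are parabolic inductions, so $i_{b\sharp}\Pi\in\CC_\varphi$. The indecomposable object $i_{b!}\pi$ receives a nonzero map from it, and thus lies in the first factor of Theorem \ref{main}.

Let $A_K\in\D$ be the completion of $i_{1!}\,\text{c-Ind}_K^{G(E)}k$, and put $\mathfrak A_K=cA_K$. Then
\[
(i_1^*T_Vi_{b!}\pi)^K=\RHom(A_K,V*i_{b!}\pi)=\RHom_\A(\mathfrak A_K,V\otimes c(i_{b!}\pi)).
\]
These identifications are functorial in $A_K$ and in the bundle $V$, which gives the equivariance.
\end{proof}

\begin{coro}
Suppose $n(\varphi)\ge1$. Let $\varphi'$ be any $L$-parameter with semisimplification $\varphi$, with arbitrary monodromy. Then there is a nonzero Hecke eigensheaf on $\Bun_G$ with eigenvalue $\varphi'$, whose stalks have cohomology of finite length in each degree.
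\end{coro}

\begin{proof}
Let $k_{\varphi'}$ be the pushforward of the structure sheaf along the point $\varphi':\operatorname{Spec}k\to\wh\X$. Then $k_{\varphi'}*\PP$ is an eigensheaf. It is nonzero, because $c$ takes it to $k_{\varphi'}\otimes\A$. For $A\in\D$, the complex $\RHom(A,k_{\varphi'}*\PP)$ is the derived fibre at $\varphi'$ of $\iHom(A,\PP)=\iHom_\A(cA,\A)$. This is coherent, since $Y$ is Gorenstein. We conclude by (Fin).
\end{proof}

\subsection{The categorical conjecture}
Takaya \cite{Tak} conjectures that a sheaf on $\Bun_G$ whose proper constant terms all vanish is supported on the elliptic components of $X$.

\begin{coro}\label{complement}
If Takaya's conjecture holds for the Levi subgroups of $G$, then $\D_\varphi\cong\Coh(\wh\X,\A)_\varphi$. If moreover $n(\varphi)=1$ and $S_\varphi$ is connected, then Conjecture \ref{conj} holds.
\end{coro}

\begin{proof}
The generators of $\D_\varphi$ found in the proof of Lemma \ref{tcomplete} then lie in $\CC_\varphi$. Under the further hypotheses, $\A=\oo$.
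\end{proof}

\begin{rema}
We end by comparing with earlier work.
\begin{enumerate}
\item Localizing the spectral action at one parameter is the idea of \cite{HJ}, and their description of the elliptic case is our starting point (Lemma \ref{elliptic}). Theorem \ref{shtukas} is a counterpart of their formula in which representations of $S_\varphi$ are replaced by coherent sheaves on the whole fibre.

\item Hansen--Mann \cite{HM} prove the categorical conjecture for $\GL_n$ over $p$-adic fields, and an induction principle for the groups they call well-understood. Both assume a compatibility between Whittaker coefficients and Eisenstein series. Zou \cite{Zou2} treats parameters of Langlands--Shahidi type for $\GL_n$, and Castro \cite{Cas} treats generic parameters under further hypotheses. Zhu \cite{Zhu} proves a tame equivalence for the stack of isocrystals. Theorem \ref{main} applies to all parameters of all tame quasisplit groups, including the exceptional ones, once $p$ does not divide the order of the Weyl group. On the other hand, we neither compare $c$ with the Whittaker functor nor glue the equivalences as $\varphi$ varies.

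\item Theorem \ref{atiyah} is a first-order analogue, on the Fargues--Fontaine curve, of the action of Beraldo's categorified ring of differential operators \cite{Ber} in the geometric Langlands program. Commutators of derived Hecke operators appear in \cite{LW}, and the Atiyah class of the stack of local systems is used in \cite{CW}.
\end{enumerate}
\end{rema}

\end{document}
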